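\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\R{{\bf R}}
\def\C{{\bf C}}
\def\cF{{\mathcal F}}
\def\cI{{\mathcal I}}
\def\eps{\varepsilon}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}

\begin{document}

\title[Divisors of arbitrary degree on abelian varieties]{Singularities of divisors of arbitrary degree on abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Koll\'ar's theorem on theta divisors to all degrees. On a simple abelian variety of dimension $g$ whose endomorphism algebra has Schur index at most $3$, a divisor of degree $d$ has log canonical threshold at least $d^{-1/g}$, with equality only for multiples of theta divisors. The bound holds asymptotically on all simple abelian varieties. For an arbitrary polarized abelian variety, we determine the infimum of the log canonical thresholds up to a factor independent of the dimension.
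\end{abstract}
\maketitle

\section{Introduction}

Koll\'ar proved in \cite{Ko} that a theta divisor in a complex abelian variety is log canonical. Ein and Lazarsfeld \cite{EL} and Hacon \cite{H1} refined this result and extended it to multitheta divisors. One would like to know how singular a divisor $D$ of degree $d=D^g/g!$ can be in an abelian variety of dimension $g$ when $d>1$. After Hacon's work in degree $2$ (\cite{H2}), Debarre and Hacon showed in \cite{DH} that the singularities remain mild on a simple abelian variety if $g>(d+1)^2/4$. They conjectured that $g>d$ is enough. This was proved by Pareschi \cite{P}, and Jiang and Liu \cite{JL} treated nonsimple abelian varieties with $g\ge d$. The recent advances \cite{MP} and \cite{HJ} on singular loci concern degree $1$. Once $d>g$, the only general bound for the log canonical threshold that we know of is $\lct(D)\ge1/d$, obtained by pushing $D$ forward to a principally polarized abelian variety.

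We place no restriction on the degree here. Define the {\em index} $n$ of a simple abelian variety $A$ by requiring that $\End(A)\otimes\Q$ have dimension $n^2$ over its center. The condition $n\le3$ is a weak one: it holds if $\End(A)$ is commutative, if $A$ is of Albert type I, II, or III, if the Picard number is less than $16$, or if $g$ has no square factor $\ge16$. The full statements are in \S\,\ref{main}; the main one is the following.

{\em Let $A$ be simple of index at most $3$. Every effective $\Q$-divisor $D$ of degree $d>0$ satisfies
$$\lct(D)\ge d^{-1/g},$$
with equality if and only if $D$ is a multiple of a theta divisor.} In particular, the multiplicity of $D$ along a subvariety of codimension $c$ is at most $c\,d^{1/g}$, so that Koll\'ar's bound persists asymptotically for all degrees subexponential in $g$. Moreover, {\em the conclusions of the Debarre--Hacon theorem hold in codimension $c$ whenever $d<2^{g/c}$.}

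For simple abelian varieties of any index, we obtain $\lct(D)\ge(1-o(1))\,d^{-1/g}$, uniformly as $g\to\infty$. For an {\em arbitrary} polarized abelian variety $(A,\ell)$, bad singularities are always explained by abelian quotients: {\em the infimum of the log canonical thresholds of the effective $\Q$-divisors of class $\ell$ lies between $1/(2\lambda)$ and $e/\lambda$, where}
$$\lambda=\max_{B}\Bigl(\frac{\deg\ell}{\deg\ell|_B}\Bigr)^{1/\codim B}$$
{\em and $B$ runs over the abelian subvarieties other than $A$.}

We do not know whether the hypothesis on the index is needed for the sharp inequality. Nor do we prove the Debarre--Hacon conclusions in all codimensions for exponentially large $d$; in codimension close to $g$, Pareschi's theorem is stronger than ours.

The proofs compare two estimates for the density of the points in which a log canonical center meets a linear subspace of complementary dimension of the universal cover. The upper bound (\S\,\ref{upper}) uses H\"ormander's estimates in the manner of Bombieri \cite{Bo}, and a count modeled on the density theorems of Landau \cite{La} and Lindholm \cite{Li}. The lower bound (\S\,\ref{lower}) is arithmetic. It extends to higher codimension, by means of the Hodge group, the determinant argument that is classical for curves and divisors (see \cite{De}). For Theorem \ref{all}, we also combine subadjunction with the Severi inequality, as Jiang does in \cite{J}. All varieties are complex.

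\section{Thresholds and centers}\label{pairs}

We follow the terminology of \cite{Ko2}. Let $D$ be a nonzero effective $\Q$-divisor on an abelian variety $A$. We write $\Nklt(A,D)$ for the closed set where the pair $(A,D)$ is not Kawamata log terminal (klt). The {\em log canonical threshold} $\lct(D)$ is the largest $t$ such that $(A,tD)$ is log canonical. It is rational, and every subvariety $Z\subsetneq A$ satisfies
\begin{equation}\label{mult}
\lct(D)\,\mult_ZD\le\codim Z.
\end{equation}
Subvarieties are always irreducible.

A subvariety $Z$ is a {\em center} of $(A,D)$ if the pair is log canonical at the generic point of $Z$, and $Z$ is the image of a divisor over $A$ with discrepancy $-1$. A log canonical pair that is not klt has a center. Assume that $(A,D)$ is log canonical, $D$ is ample, and $Z$ is a minimal center. By Kawamata's subadjunction theorem \cite{Ka}, $Z$ is normal and, for each rational $\eta>0$, there is an effective $\Q$-divisor $\Delta$ on $Z$ with
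\begin{equation}\label{subadj}
K_Z+\Delta\sim_\Q(1+\eta)D|_Z.
\end{equation}

The multiplier ideal of $D$ has zero set $\Nklt(A,D)$. If $D$ is a prime divisor, the zero set of its adjoint ideal has codimension at least $2$. It is the locus where $(A,D)$ is not canonical, and also the locus where $D$ fails to be normal with rational singularities (\cite{EL}, Proposition 3.1; \cite{Ko2}, Theorems 7.9 and 11.1).

\section{Cohomology classes on abelian varieties}\label{classes}

Write $A=V/\Lambda$, with $V$ a complex vector space of dimension $g$, and view real cohomology classes as alternating forms on $V$. Let $\ell$ be an ample rational class. Its {\em degree} is $d=\deg\ell=\ell^g/g!$ (equal to $1$ if $g=0$). A polarization is an ample integral class, and a theta divisor is an effective integral divisor of degree $1$. We give $V$ the Hermitian norm for which $\ell=\frac i2\partial\bar\partial|z|^2$. The volume of $A$ is then $d$.

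A {\em $c$-plane} is a complex vector subspace $\Pi\subset V$ of dimension $c$. For $\zeta\in H^{2c}(A,\R)$, we define the real number $\zeta_\ell(\Pi)$ by
$$\zeta|_\Pi=\zeta_\ell(\Pi)\,\frac{\ell^c}{c!}\Big|_\Pi,$$
and we call $\zeta$ {\em positive} if $\zeta_\ell(\Pi)>0$ for all $c$-planes $\Pi$. If $\Pi'$ is a $(c+j)$-plane with an orthonormal basis, we have
\begin{equation}\label{trace}
\Bigl(\zeta\cdot\frac{\ell^j}{j!}\Bigr)_{\!\ell}(\Pi')=\sum_\Pi\zeta_\ell(\Pi),
\end{equation}
where $\Pi$ runs over the $\binom{c+j}{c}$ coordinate $c$-planes of $\Pi'$. For $\Pi'=V$, the left side is $\frac1d\int_A\zeta\cdot\ell^j/j!$.

Let $Z$ be a subvariety of codimension $c$ and let $\Pi$ be a $c$-plane. Pulling back the volume form of $\Pi^\perp$ by the orthogonal projection defines a measure $\nu$ on the smooth locus of $Z$, of total mass
\begin{equation}\label{mass}
\nu(Z)=d\,[Z]_\ell(\Pi).
\end{equation}

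Assume that $A$ is simple. Every nonzero effective $\Q$-divisor is then ample. By a theorem of Ran (\cite{R}, \S\,II), $Z$ is geometrically nondegenerate: no nonzero decomposable holomorphic $(g-c)$-form on $A$ restricts to zero on the smooth locus of $Z$. By \eqref{mass}, {\em the class of any nonzero effective cycle on $A$ is positive.} Finally, by Albert's classification (\cite{Mu}, \S\,21), if the index $n$ is at least $3$, then $A$ is of type IV and $n^2$ divides both $g$ and the Picard number.

\section{Bounds for singularities in every degree}\label{main}

We now state and prove the main results. They rest on Proposition \ref{density}, Corollary \ref{strict}, and Proposition \ref{norm}, which are established independently in \S\,\ref{upper} and \S\,\ref{lower}.

\begin{theo}\label{sharp}
Let $A$ be a simple abelian variety of dimension $g$ and index at most $3$, and let $D$ be an effective $\Q$-divisor of degree $d>0$. Then
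$$\lct(D)\ge d^{-1/g},$$
and equality holds if and only if $D$ is a rational multiple of a theta divisor.
\end{theo}

Equivalently, $(A,D)$ is klt whenever $D^g\le g!$, unless $D$ is a theta divisor. When the class of $D$ is integral, the same method gives more.

\begin{theo}\label{exact}
Let $A$ be a simple abelian variety of dimension $g$ and index at most $3$. Let $\ell$ be a polarization of degree $d<2^{g/k}$, where $k$ is a positive integer.
\begin{itemize}
\item[{\rm a)}] Every effective divisor of class $\ell$ is prime. Outside a closed subset of codimension $>k$ in $A$, it is normal with rational singularities.
\item[{\rm b)}] If $D$ is an effective $\Q$-divisor of class $\ell$ that is not integral, $\Nklt(A,D)$ has codimension $>k$ in $A$.
\end{itemize}
\end{theo}

The bound on $d$ is optimal for $k=1$, as twice a theta divisor shows.

\begin{proof}[Proof of Theorems \ref{sharp} and \ref{exact}]
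For Theorem \ref{sharp}, rescale $D$ so that $\lct(D)=1$, and let $\ell$ be its class. We must show that $d\ge1$, with equality if and only if $D$ is a theta divisor.

If $\lfloor D\rfloor\ne0$, write $D=E+D'$, with $E$ prime and $D'$ effective. Then $d\ge\deg E\ge1$, and $d=1$ exactly when $D'=0$ and $\deg E=1$.

If $\lfloor D\rfloor=0$, let $Z$ be a center of $(A,D)$ and let $c$ be its codimension. Since $n\le3$, the integer $c$ is congruent to $0$ or $\pm1$ modulo $n$. By Proposition \ref{norm} and Corollary \ref{strict}, some $c$-plane $\Pi$ satisfies
$$d^{-c/g}\le[Z]_\ell(\Pi)<1.$$
Hence $d>1$, and Theorem \ref{sharp} is proved.

We turn to Theorem \ref{exact}. Let $D$ be an effective $\Q$-divisor of class $\ell$. If $D=E+D'$, with $E$ prime and $D'$ effective and nonzero, $\ell$ is a sum of two positive integral classes. Proposition \ref{norm}, with $c=1$, then gives $d\ge2^g$, which is excluded. So either $D$ is prime or $\lfloor D\rfloor=0$. Let $W$ be the locus where $(A,D)$ is not canonical in the first case, and not klt in the second.

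Let $Z$ be a component of $W$, of codimension $c$, and let $t\le1$ be the log canonical threshold of $D$ at the generic point of $Z$. We claim that $Z$ is a center of $(A,tD)$. If $t<1$ or $\lfloor D\rfloor=0$, this holds because $\Nklt(A,tD)\subset W$. If $t=1$ and $D$ is prime, discrepancies are integers, so some exceptional divisor with image $Z$ has discrepancy $-1$.

Corollary \ref{strict} now gives $0<[Z]_\ell(\Pi)<t^c\le1$ for every $c$-plane $\Pi$. The class $\ell^c/c!$ is integral, so
$$\frac{\ell^c}{c!}=[Z]+\Bigl(\frac{\ell^c}{c!}-[Z]\Bigr)$$
is a sum of two positive integral Hodge classes. Proposition \ref{norm} yields $1\ge2d^{-c/g}$, that is, $d\ge2^{g/c}$. Therefore $c>k$.
\end{proof}

For an effective divisor $D$, let $\Sing_kD$ be the set of its points of multiplicity at least $k$.

\begin{coro}\label{loci}
Let $A$ be a simple abelian variety of dimension $g$ and index at most $3$, with a polarization $\ell$ of degree $d$. Let $D$ be an effective divisor of class $m\ell$, with $m\ge1$. For all $k\ge1$, we have
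$$\codim_A\Sing_{mk}D\ge k\,d^{-1/g}.$$
If $k\ge2$ and $d<2^{g/k}$, this codimension is $>k$.
\end{coro}

\begin{proof}
The first assertion follows from Theorem \ref{sharp} and \eqref{mult}. For the second, suppose that $\frac1mD$ has multiplicity $\ge k$ along a subvariety $Z$ of codimension $\le k$. Blowing up $Z$ shows that $(A,\frac1mD)$ is not klt along $Z$. If $\frac1mD$ is prime, $Z$ has codimension at least $2$ and the pair is not canonical along $Z$. Either way, this contradicts Theorem \ref{exact}.
\end{proof}

We now drop all hypotheses on $A$. For an ample rational class $\ell$, let $\alpha(\ell)$ be the infimum of $\lct(D)$ over the effective $\Q$-divisors $D$ of class $\ell$; this is Tian's invariant. Set
$$\lambda(\ell)=\max_B\Bigl(\frac{\deg\ell}{\deg\ell|_B}\Bigr)^{1/\codim B},$$
where $B$ runs over the abelian subvarieties other than $A$, including $0$. The maximum exists because the numbers $\deg\ell|_B$ have bounded denominators. If $A$ is simple, $\lambda(\ell)=d^{1/g}$.

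\begin{theo}\label{all}
Let $A$ be an abelian variety of dimension $g>0$ and let $\ell$ be an ample rational class of degree $d$.
\begin{itemize}
\item[{\rm a)}] We have $\ \dfrac1{2\lambda(\ell)}\le\alpha(\ell)\le\dfrac e{\lambda(\ell)}$.
\item[{\rm b)}] If $A$ is simple of index $n$, we have $\alpha(\ell)\ge g^{-\sqrt{n/g}}\,d^{-1/g}$.
\end{itemize}
\end{theo}

Since $n\le\max(2,\sqrt g)$, the factor $g^{-\sqrt{n/g}}$ is $1-O(g^{-1/4}\log g)$.

\begin{proof}
Let $B\ne A$ be an abelian subvariety of codimension $b$, let $C$ be its orthogonal complement for $\ell$, and let $p:A\to A/B$ be the quotient map. Let $\bar\ell$ be the class on $A/B$ whose pullback to $C$ is $\ell|_C$. The isogenies $C\to A/B$ and $B\times C\to A$ have the same degree, so $\deg\bar\ell=\deg\ell/\deg\ell|_B$.

\medskip
\noindent{\bf Upper bound in a).} Choose $B$ so that $\deg\bar\ell=\lambda(\ell)^b$. For any $0<\mu<(b!)^{1/b}\lambda(\ell)$, a dimension count gives an effective $\Q$-divisor of class $\bar\ell$ with multiplicity at least $\mu$ at the origin. The class $\ell-p^*\bar\ell$ is nef and rational, hence is the class of an effective $\Q$-divisor. By \eqref{mult}, $\alpha(\ell)\le b/\mu$. We conclude since $b\le e\,(b!)^{1/b}$.

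\medskip
\noindent{\bf Lower bound in a).} Let $D$ be an effective $\Q$-divisor of class $\ell$. After rescaling $D$ and $\ell$, we may assume $\lct(D)=1$, and we must prove $\lambda(\ell)\ge1/2$. Let $Z$ be a minimal center of $(A,D)$, of codimension $c$. Take for $B$ the neutral component of its stabilizer, and set $\bar Z=p(Z)$ and $k=\dim\bar Z=b-c$. Proposition \ref{density}, applied to the $c$-planes tangent to $C$, and \eqref{trace} give
\begin{equation}\label{up}
\frac{\bar\ell^k\cdot\bar Z}{k!}\le\binom bc\deg\bar\ell.
\end{equation}

We claim that the left side is at least $1$. This is clear if $k=0$. Otherwise, let $X$ be a desingularization of $\bar Z$ and set $Y=Z\cap C$. The maps $B\times Y\to Z$ and $Y\to\bar Z$ are finite and \'etale. Pull \eqref{subadj} back to $B\times Y$ and restrict it to a general slice $\{x\}\times Y$. We obtain $K_Y+\Delta_Y\equiv(1+\eta)\ell|_Y$, with $\Delta_Y$ effective. Pluricanonical forms on a desingularization of $Y$ give sections of the multiples of $K_Y+\Delta_Y$, and volumes are multiplicative in \'etale covers. Letting $\eta\to0$, we get $\vol(K_X)\le\bar\ell^k\cdot\bar Z$.

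Since $\bar Z$ has finite stabilizer, $X$ is of general type and $\chi(X,\omega_X)\ge1$ (\cite{EL}, Theorem 3). The Severi inequality for varieties of general type and maximal Albanese dimension (\cite{Ba}, \cite{Zh}) reads $\vol(K_X)\ge2\,k!\,\chi(X,\omega_X)$. The claim follows, and \eqref{up} gives
\begin{equation}\label{binom}
\deg\bar\ell\ge\binom bc^{-1}\ge2^{-b}.
\end{equation}
This proves a).

\medskip
\noindent{\bf Proof of b).} We keep this notation. Now $B=0$, and we must prove $d\ge g^{-\sqrt{ng}}$. By \eqref{binom}, $d\ge g^{-c}$, so we may assume $c>\sqrt{ng}$. As $n$ divides $g$, there is an integer $j$ with $0\le j<n$ and $j\le k$ such that $n$ divides $c+j$. We construct a positive integral Hodge class $\zeta$ such that
\begin{equation}\label{aux}
\zeta_\ell(\Pi)\le([Z]\cdot\ell^j)_\ell(\Pi)\qquad\hbox{for all $(c+j)$-planes $\Pi$.}
\end{equation}

If $j=0$, take $\zeta=[Z]$. Otherwise, choose the desingularization $f:X\to Z$ so that the Gauss map of $Z$ becomes a morphism on $X$. The holomorphic $k$-forms of $A$ then generate an invertible subsheaf $M$ of $\omega_X$. It is big, because the Gauss map of a subvariety with finite stabilizer is generically finite (\cite{GH}, \S\,4). Hence $\zeta=f_*(c_1(M)^j)$ is the class of a nonzero effective cycle. For $m$ divisible enough, the $m$th powers of the same forms are sections of $m(K_Z+\Delta)$, so that $f^*(K_Z+\Delta)-M$ is $\Q$-linearly equivalent to an effective $\Q$-divisor. Thus $f^*\ell-c_1(M)$ is pseudoeffective. Since $f^*\ell$ and $c_1(M)$ are represented by semipositive forms, \eqref{aux} follows from
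$$f^*\ell^j-c_1(M)^j=\bigl(f^*\ell-c_1(M)\bigr)\sum_{i=0}^{j-1}f^*\ell^i\,c_1(M)^{j-1-i}.$$

By \eqref{trace} and Proposition \ref{density}, the right side of \eqref{aux} is at most $j!\binom{c+j}c\le g^n$. Proposition \ref{norm} gives $d^{-(c+j)/g}\le g^n$, hence $d\ge g^{-ng/c}\ge g^{-\sqrt{ng}}$.
\end{proof}

\section{The density of a center}\label{upper}

We bound here the class of a center from above. The idea is that the points in which a center meets an affine subspace of $V$ can be separated by entire functions of controlled growth, hence by polynomials of controlled degree.

\begin{prop}\label{density}
Let $D$ be an effective $\Q$-divisor with ample class $\ell$ on an abelian variety $A$. Let $Z$ be a center of $(A,D)$, of codimension $c$, and let $\Pi$ be a $c$-plane.
\begin{itemize}
\item[{\rm a)}] We have $[Z]_\ell(\Pi)\le1$.
\item[{\rm b)}] The inequality is strict if, for some isogeny $p:A'\to A$ and some $\eps>0$, the set $p^{-1}(Z)$ lies in an effective integral divisor of class $(1-\eps)p^*\ell$.
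\end{itemize}
\end{prop}

\begin{proof}
Fix a real number $s>1$. For an entire function $F$ on $\Pi$, set
$$\|F\|(z)=|F(z)|\,e^{-s\pi|z|^2/2}.$$
Let $B_R$ be the closed ball of radius $R$ centered at $0$ in $\Pi$.

\medskip
\noindent{\bf Step 1: isolating $Z$.} Let $E$ be a divisor over $A$ with image $Z$ and discrepancy $-1$ for $(A,D)$. Let $H$ be half the sum of a large number of general divisors containing $Z$, taken in a sufficiently ample linear system of class proportional to $\ell$. Then $(A,H)$ is klt outside $Z$, and $E$ has discrepancy $\le-1$ for $(A,H)$. For rational $0<\eta<1$, set $D'=(1-\eta)D+\eta H$. Since discrepancies are affine functions of the divisor, $Z$ is an irreducible component of $W=\Nklt(A,D')$. We take $\eta$ so small that $D'$ has class $t\ell$ with $t<s$.

A suitable power of the norm of a theta function for a multiple of $D'$ is a continuous function $u:A\to[0,1]$ with the following properties. For each $y\in A$, the function $z\mapsto\log u(y+z)+t\pi|z|^2$ is plurisubharmonic on $V$; and $W$ is the set of points near which $1/u$ is not integrable.

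Let $Z^\circ$ be the set of smooth points of $Z$ that lie on no other component of $W$ and at which $Z$ is transverse to $\Pi$. It has full measure for the measure $\nu$ of \S\,\ref{classes}. On a compact subset of $Z^\circ$, there is a $\rho>0$ such that
\begin{equation}\label{sep}
y+z\notin W\qquad\hbox{for all $z\in\Pi$ with $0<|z|\le\rho$.}
\end{equation}
The sum map $Z^\circ\times\Pi\to A$ is a local biholomorphism. By Fubini's theorem,
$$I(y)=\int_{z\in\Pi,\ \rho/2\le|z|\le\rho}\frac1{u(y+z)}$$
is therefore finite for almost all $y$ in this compact set. We can thus choose $\rho$ and a Borel set $K\subset Z^\circ$, with $\nu(K)$ as close to $\nu(Z)$ as we wish, such that \eqref{sep} holds for all $y\in K$ and $I$ is bounded on $K$.

\medskip
\noindent{\bf Step 2: peak functions.} Fix a smooth function $\chi$ on $\Pi$, equal to $1$ on $B_{\rho/2}$ and to $0$ outside $B_\rho$. For $y\in K$, consider the weight $\psi(z)=\log u(y+z)+s\pi|z|^2$ on $\Pi$. Since $\psi-(s-t)\pi|z|^2$ is plurisubharmonic, H\"ormander's theorem (see \cite{Dem}) provides a function $w$ with $\bar\partial w=\bar\partial\chi$ and
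$$\int_\Pi|w|^2e^{-\psi}\le C\,I(y),$$
where $C$ does not depend on $y$. The function $f_y=\chi-w$ is entire.

By the Ohsawa--Takegoshi theorem (see \cite{Dem}), nonintegrability of a plurisubharmonic weight is preserved under restriction to a submanifold. So $e^{-\psi}$ is not integrable near any $z\in\Pi$ with $y+z\in Z$, and the continuous function $w$ vanishes at every such $z$. In view of \eqref{sep},
$$f_y(0)=1,\qquad f_y(z)=0\quad\hbox{if $z\ne0$ and $y+z\in Z$.}$$
Since $u\le1$, the integrals $\int_\Pi\|f_y\|^2$ are bounded. By the mean value inequality, the functions $\|f_y\|$ are then bounded uniformly in $y\in K$.

For $x\in V$, set $K_x=\{a\in B_R\mid x+a\in K\bmod\Lambda\}$. For $a\in K_x$, set
$$F_a(z)=f_{x+a}(z-a)\,e^{s\pi(\langle z,a\rangle-|a|^2/2)},$$
where the Hermitian product is linear in the first variable. We have $\|F_a\|(z)=\|f_{x+a}\|(z-a)$. So $\|F_a\|$ is uniformly bounded, equals $1$ at $a$, and vanishes at the other points of $K_x$. The change of variables formula for the difference map $K\times B_R\to A$ shows that
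\begin{equation}\label{mean}
\hbox{the mean value of $\#K_x$ over $x\in A$ is }\ \frac{\nu(K)}d\,\vol(B_R).
\end{equation}

\medskip
\noindent{\bf Step 3: additional points.} In case a), set $\Gamma_x=\varnothing$ and $\kappa=0$. In case b), let $\sigma$ be a normalized theta function for the given divisor. The function $h(z)=|\sigma(z)|e^{-(1-\eps)\pi|z|^2/2}$ descends to $A'$ and vanishes on $p^{-1}(Z)$. Scale $\sigma$ so that $h\ge1$ on at least half of the volume of $A'$. Choose a lattice $\Gamma\subset\Pi$ so sparse that
$$\sum_{\gamma\in\Gamma,\ \gamma\ne0}e^{-\eps\pi|\gamma|^2/2}\le\frac12,$$
and set $\Gamma_x=\{a\in\Gamma\cap B_R\mid h(x+a)\ge1\}$. This set is disjoint from $K_x$. As $R\to\infty$, the mean value of $\#\Gamma_x$ over $x\in A'$ is at least $(\kappa+o(1))\vol(B_R)$, where $\kappa=1/(2\vol(\Pi/\Gamma))$ depends neither on $s$ nor on $K$.

Put $\eps'=s-1+\eps$. For $a\in\Gamma_x$, set
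$$F_a(z)=\sigma(x+z)\,e^{-(1-\eps)\pi(\langle z,x\rangle+|x|^2/2)}\,e^{\eps'\pi(\langle z,a\rangle-|a|^2/2)}.$$
Then $\|F_a\|(z)=h(x+z)\,e^{-\eps'\pi|z-a|^2/2}$ is uniformly bounded and vanishes on $K_x$.

\medskip
\noindent{\bf Step 4: counting.} Consider the square matrix
$$M=\bigl(F_a(b)\,e^{-s\pi|b|^2/2}\bigr)_{a,b\in K_x\cup\Gamma_x}.$$
Its entries are bounded, and its size is $O(R^{2c})$ by \eqref{sep}. It is block triangular. The block indexed by $K_x$ is diagonal with entries of modulus $1$. In the block indexed by $\Gamma_x$, the diagonal entries have modulus at least $1$; in each column, the moduli of the other entries add up to at most half that of the diagonal entry. Hence $M$ is invertible, and the norm of $M^{-1}$ is bounded by a polynomial in $R$, uniformly in $x$.

Set $r=sR$ and $N=\lceil s\pi r^2\rceil$. Let $P_a$ be the sum of the terms of degree $<N$ in the Taylor series of $F_a$ at $0$. By Cauchy's inequalities on the line $\C z$, the term of degree $j$ is $O\bigl((|z|/r)^je^{s\pi r^2/2}\bigr)$ at $z$. For $z\in B_R$ and $v=|z|^2/r^2\le s^{-2}$, we obtain
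$$\|F_a-P_a\|(z)=O\Bigl(\exp\bigl(\tfrac12s\pi r^2(\log v+1-v)\bigr)\Bigr)=O\bigl(e^{-\beta R^2}\bigr)$$
for some $\beta>0$, because $\log v+1-v$ is negative and increasing on $(0,1)$. For $R$ large, independently of $x$, the matrix $M$ therefore remains invertible when each $F_a$ is replaced with $P_a$. The polynomials $P_a$ are then linearly independent, so that
$$\#K_x+\#\Gamma_x\le\binom{N+c-1}c=\bigl(s^{3c}+o(1)\bigr)\frac{\pi^cR^{2c}}{c!}.$$

We average over $x$, divide by $\vol(B_R)=\pi^cR^{2c}/c!$, and let $R\to\infty$. By \eqref{mean}, this gives $\nu(K)/d+\kappa\le s^{3c}$. Finally, let $\nu(K)\to\nu(Z)$ and then $s\to1$. By \eqref{mass}, we obtain $[Z]_\ell(\Pi)\le1-\kappa$.
\end{proof}

On a simple abelian variety, generic vanishing supplies the divisor required in b).

\begin{coro}\label{strict}
Let $D$ be an effective $\Q$-divisor of class $\ell$ on a simple abelian variety $A$, and let $Z$ be a center of $(A,D)$, of codimension $c$. Assume either that $\lfloor D\rfloor=0$, or that $D$ is prime and $Z\ne D$. Then $0<[Z]_\ell(\Pi)<1$ for every $c$-plane $\Pi$.
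\end{coro}

\begin{proof}
Positivity was recalled in \S\,\ref{classes}. If $\lfloor D\rfloor=0$, choose an isogeny $p:A'\to A$ and a line bundle $L$ on $A'$ with $L\sim_\Q p^*D$, and let $\cI$ be the multiplier ideal of $p^*D$. If $D$ is prime, let $p$ be the identity, $L$ the line bundle of $D$, and $\cI$ the adjoint ideal. In both cases, the zero set of $\cI$ contains $p^{-1}(Z)$ and has codimension at least $2$.

Set $\cF=L\otimes\cI$. By \cite{DH}, Lemma 6.a) and the proof of Theorem 1, each component of
$$V_i=\{P\in\Pic^0(A')\mid H^i(A',\cF\otimes P)\ne0\}$$
is a translate of an abelian subvariety of codimension at least $i$. Suppose $V_0\ne\Pic^0(A')$. Since $A'$ is simple, all the $V_i$ are finite, so the Fourier--Mukai transform of $\cF$ has finite support. The Chern character of $\cF$ is then concentrated in degree $0$, which is absurd because $c_1(\cF)=c_1(L)$. Hence $h^0(A',\cF\otimes P)>0$ for all $P$.

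Jiang and Pareschi \cite{JP} proved that the function
$$\frac ab\longmapsto b^{-2g}\,h^0\bigl(A',[b]^*\cF\otimes L^{ab}\otimes P\bigr)\qquad(P\hbox{ general})$$
is well defined and continuous on $\Q$, where $[b]$ is multiplication by $b>0$. It is positive at $0$, hence at $-1/b$ for $b\gg0$. This gives an effective divisor of class $(1-\frac1b)[b]^*p^*\ell$ containing the inverse image of $Z$ by $p\circ[b]$, and Proposition \ref{density}.b) applies.
\end{proof}

\section{Positive integral Hodge classes}\label{lower}

It remains to show that a positive integral Hodge class cannot be small on all planes.

The {\em Hodge group} $G$ of $A$ is the smallest algebraic subgroup of ${\rm GL}(\Lambda\otimes\Q)$ whose real points contain the circle of complex homotheties of $V$ of modulus $1$. It is connected and reductive, it fixes all Hodge classes, and its commutant is $\End(A)\otimes\Q$. Moreover, each irreducible constituent of $\Lambda\otimes\C$ is {\em minuscule}: its weights form a single orbit under the Weyl group (\cite{Del}, \S\,1.3; \cite{Se}, \S\,3). These weights therefore have multiplicity one, and nonisomorphic constituents have no weight in common.

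Assume that $A$ is simple of index $n$. Then $\End(A)\otimes\C$ is a product of algebras of $n\times n$ matrices, so each constituent occurs $n$ times. For any maximal torus $S$ of $G_\C$, the weight decomposition thus has the form
\begin{equation}\label{weights}
\Lambda\otimes\C=\bigoplus_{i=1}^m\,(H_i\oplus H_{-i}),\qquad\dim H_{\pm i}=n,\qquad mn=g,
\end{equation}
where $H_i$ and $H_{-i}$ have opposite weights. Indeed, $S$ preserves the nondegenerate form $\ell$, which pairs $H_i$ with $H_{-i}$; and $0$ is not a weight, because $S$ contains a conjugate of the circle.

\begin{prop}\label{norm}
Let $A$ be a simple abelian variety of dimension $g$ and index $n$, and let $\ell$ be an ample rational class of degree $d$. Let $c\in\{1,\dots,g\}$ be congruent to $0$ or $\pm1$ modulo $n$. If $\xi\in H^{2c}(A,\Z)$ is a sum of $s$ positive integral Hodge classes, there is a $c$-plane $\Pi$ such that
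$$\xi_\ell(\Pi)\ge s\,d^{-c/g}.$$
\end{prop}

\begin{proof}
Write $c=qn+r$, with $0\le q<m$, $r\ge1$, and $r\in\{1,n-1,n\}$. Every element of $\bigwedge^rH_j$ is then decomposable; this is the only use of the hypothesis on $c$. Set $\omega=\ell^c/c!$.

Consider the pairs $(I,j)$, where $I\subset\{1,\dots,m\}$ has $q$ elements and $j\in\{1,\dots,m\}$ is not in $I$. Let $e_I$ generate the top exterior power of $\bigoplus_{i\in I}(H_i\oplus H_{-i})$. A rational Hodge class $\zeta$ of degree $2c$ defines a pairing
$$B^\zeta_{I,j}:\textstyle\bigwedge^rH_j\times\bigwedge^rH_{-j}\longrightarrow\C,\qquad(u,v)\longmapsto\zeta(e_I\wedge u\wedge v)$$
between two spaces of dimension $\rho=\binom nr$. The pairing $B^\omega_{I,j}$ is nondegenerate. We set
$$y(\zeta)=\prod_{(I,j)}\frac{\det B^\zeta_{I,j}}{\det B^\omega_{I,j}}.$$
This number depends neither on the choice of bases nor on the labeling of the weights in \eqref{weights}. It is homogeneous in $\zeta$, of degree $R$ equal to $\rho$ times the number of pairs $(I,j)$.

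The maximal tori of $G_\C$ are conjugate under $G(\C)$, which fixes $\zeta$ and $\omega$. So $y(\zeta)$ does not depend on $S$ either. Since the automorphisms of $\C$ permute the maximal tori, they fix $y(\zeta)$. Hence {\em $y(\zeta)$ is rational.} We now compute it with two different tori.

\medskip
\noindent{\bf A real torus.} Take $S$ defined over $\R$ and containing the circle. Then $S(\R)$ acts on $V$ by unitary transformations. We may label the weights so that its eigenspaces $V_1,\dots,V_m$ in $V$ satisfy $H_i=V_i^{1,0}$ and $H_{-i}=\overline{H_i}$.

A nonzero $u\in\bigwedge^rH_j$ is decomposable, so it defines an $r$-plane $U\subset V_j$ and a $c$-plane $\Pi_u=U\oplus\bigoplus_{i\in I}V_i$. The vector $e_I\wedge u\wedge\bar u$ generates the top exterior power of $\Pi_u\otimes_\R\C$, so that
$$B^\zeta_{I,j}(u,\bar u)=\zeta_\ell(\Pi_u)\,B^\omega_{I,j}(u,\bar u).$$
After rescaling $e_I$, the form $B^\omega_{I,j}(u,\bar v)$ is Hermitian and positive definite. If $\zeta$ is positive, so is the form $B^\zeta_{I,j}(u,\bar v)$, and each of its eigenvalues relative to the first form is one of the numbers $\zeta_\ell(\Pi_u)$.

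For positive $\zeta$, we thus have $y(\zeta)>0$, and $N(\zeta)=y(\zeta)^{1/R}$ is a geometric mean of values of $\zeta_\ell$. Therefore
\begin{equation}\label{super}
N(\zeta)\le\max_\Pi\zeta_\ell(\Pi)\qquad\hbox{and}\qquad N(\zeta+\zeta')\ge N(\zeta)+N(\zeta')
\end{equation}
for positive $\zeta$ and $\zeta'$. The second inequality is Minkowski's determinant inequality, applied to the direct sum of these Hermitian forms over all $(I,j)$.

\medskip
\noindent{\bf An algebraic torus.} Now take $S$ defined over $\overline\Q$, and let $\zeta$ be integral. Choose a one-parameter subgroup of $S$ that has distinct weights on the $2m$ spaces $H_{\pm i}$. For each integer $w$, let $F^w\subset\Lambda\otimes\overline\Q$ be the sum of the eigenspaces of weight at least $w$. Over the ring $\overline\Z$ of all algebraic integers, finitely generated torsion-free modules are free. So $\Lambda\otimes\overline\Z$ has a basis $(x_a)$ adapted to the filtration $F^\bullet$. Write
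$$x_a=x'_a+(\hbox{terms of higher weight}),$$
where $x'_a$ is a nonzero weight vector. The $x'_a$ provide a basis of each $H_{\pm i}$, and the change of basis from $(x_a)$ to $(x'_a)$ is unipotent.

Being invariant under $S$, the form $\zeta$ vanishes on any family of weight vectors of nonzero total weight. If the weights of $x'_{a_1},\dots,x'_{a_{2c}}$ add up to $0$, we thus have
$$\zeta(x'_{a_1}\wedge\dots\wedge x'_{a_{2c}})=\zeta(x_{a_1}\wedge\dots\wedge x_{a_{2c}})\in\overline\Z.$$
When $e_I$ and the bases of $\bigwedge^rH_{\pm j}$ are built from the $x'_a$, every $\det B^\zeta_{I,j}$ is therefore an algebraic integer.

Let $p_i$ be the determinant, in the same bases, of the pairing induced by $\ell$ on $H_i\times H_{-i}$. The Pfaffian of $\ell$ in a basis of $\Lambda$ is $\pm d$, so $p_1\cdots p_m$ is the product of $d$ and a unit of $\overline\Z$. Since $\binom{n-1}{r-1}=\rho r/n$, we have
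$$\det B^\omega_{I,j}=\pm\,p_j^{\rho r/n}\prod_{i\in I}p_i^\rho.$$
In the product over all $(I,j)$, the $p_i$ all occur with the same exponent, and these exponents add up to $R(q+r/n)=Rc/n$. Each one is thus equal to $Rc/g$. It follows that $d^{Rc/g}\,y(\zeta)$ is an algebraic integer.

\medskip
If $\zeta$ is both integral and positive, $d^{Rc/g}\,y(\zeta)$ is therefore a positive integer, so that $N(\zeta)\ge d^{-c/g}$. The proposition now follows from \eqref{super}.
\end{proof}

\begin{rema}\upshape
The hypothesis on the index enters Theorems \ref{sharp} and \ref{exact} only through the congruence in Proposition \ref{norm}. On any simple abelian variety, we still have $D^g\ge g!$ as soon as $(A,D)$ has a center whose codimension is $0$ or $\pm1$ modulo $n$.

Simplicity cannot just be omitted. Let $A$ be a product of $g\ge2$ elliptic curves, let $F_i$ be a fiber of the $i$th projection, and set $D=dF_1+F_2+\dots+F_g$, with $d\ge2$. This divisor has degree $d$ and threshold $1/d$, and its class $\ell$ satisfies $\lambda(\ell)=d$. It is natural to ask whether $\alpha(\ell)\ge1/\lambda(\ell)$ holds for every polarized abelian variety. Theorem \ref{all}.a) proves this up to a factor $2$.
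\end{rema}

\end{document}
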